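# Weak functoriality of big Cohen–Macaulay algebras via Witt vectors and Galois conjugation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, elementary proof of André's theorem that big Cohen–Macaulay algebras exist weakly functorially, including its refinement for perfectoid $R^+$-algebras. We construct Cohen–Macaulay algebras only over power series rings, but we make them absolutely integrally closed domains. Galois conjugation then gives the general case. No theorem about perfectoid rings is used, and no existence theorem for Cohen–Macaulay algebras is assumed in any characteristic.

## 1. Introduction

Rings are commutative, "complete" includes separated, and complete local rings are noetherian. A sequence is *regular* on a ring $B$ if each term is a nonzerodivisor modulo the preceding ones and the sequence generates a proper ideal. An algebra over a noetherian local ring $R$ is *Cohen–Macaulay* if every system of parameters of $R$ is regular on it.

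An *aic domain* (absolutely integrally closed domain) is a domain over which every nonconstant monic polynomial has a root. For a domain $R$, we write $R^+$ for its integral closure in an algebraic closure of its fraction field.

For a perfect field $k$ of characteristic $p$, let $\mathcal O_k$ be the $p$-adic completion of $W(k)[p^{1/p^\infty}]$. As in [A3], an $\mathcal O_k$-algebra $C$ is *perfectoid* if it is $p$-adically complete and $p$-torsion-free, and Frobenius induces an isomorphism $C/p^{1/p}\to C/p$.

**Theorem.** *Let $R_0\xrightarrow{f_1}\cdots\xrightarrow{f_n}R_n$ be local homomorphisms of complete local domains, and let $f_i^+\colon R_{i-1}^+\to R_i^+$ be any extensions of the $f_i$. There is a commutative diagram of rings*

$$
\begin{array}{ccccccc}
R_0^+&\xrightarrow{f_1^+}&R_1^+&\longrightarrow&\cdots&\xrightarrow{f_n^+}&R_n^+\\
\downarrow&&\downarrow&&&&\downarrow\\
C_0&\longrightarrow&C_1&\longrightarrow&\cdots&\longrightarrow&C_n
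\end{array}
$$

*in which each $C_i$ is a Cohen–Macaulay $R_i$-algebra.*

*Suppose the residue characteristic is $p>0$, and let $k$ be an algebraic closure of the residue field of $R_n$. Then the bottom row can be taken to be a sequence of $\mathcal O_k$-algebras that are aic domains, with $C_i$ perfectoid if $R_i$ has mixed characteristic and perfect if $R_i$ has characteristic $p$.*

Extensions $f_i^+$ always exist (Lemma 8). So this contains both main theorems of André's paper [A3, Theorems 1.1.1 and 1.2.1], as well as his version for sequences [A3, Theorem 4.4.1]. His intermediate Theorem 4.1.1, in which the first algebra is prescribed, is neither needed nor reproved here.

### Previous proofs

Hochster and Huneke [HH1, HH2] proved weak functoriality in equal characteristic. In mixed characteristic, André [A2] proved existence, Shimomoto [Sh] constructed perfectoid examples, and Heitmann and Ma [HM] proved a special case of functoriality. The general case has the following proofs.

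- André [A3] uses his perfectoid Abhyankar lemma [A1], his flatness lemma [A2], Dietz's theory of seeds [Di], and solid closure.
- Gabber gave another construction within perfectoid theory, using ultraproducts in place of algebra modifications [Ga], [GR, §17.5].
- Ma, Schwede, Tucker, Waldron and Witaszek [MSTWW, Appendix A] shorten André's argument. They use the perfectoidization and almost purity theorems of [BS], together with André's result from solid closure.
- Bhatt [Bh] proves that the $p$-adic completion of $R^+$ is Cohen–Macaulay. Functoriality follows at once, but the proof uses prismatic cohomology and a $p$-adic Riemann–Hilbert functor.

For existence alone, Ma [Ma] gives a short proof that takes the flatness lemma as its input.

### What is new

The contribution is the proof. It uses no almost ring theory, almost purity, adic spaces, prismatic cohomology, seeds or solid closure, and it proves the flatness statement that it needs.

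The simplification is that we never have to pass to a *prescribed* irreducible component. Doing so is what requires the delicate nonvanishing statement [A3, Proposition 2.5.1]. Instead we repeat two operations over a power series ring $A$: adjoin a root of a monic polynomial, and, given $ab=0$, kill one of $a$ and $b$. The result is an aic domain, so it automatically receives a map from $A^+$. We have no control over which factors were killed. Since $A$ is normal, an automorphism of $A^+$ corrects for this afterwards.

The ingredients have precedents. Modifying in characteristic $p$ and then untilting is Shimomoto's idea. Lemma 5 is a form of André's flatness lemma. Its proof is the prismatic envelope construction of [BS, Theorem 7.14], written out in Witt coordinates in the spirit of Drinfeld and Bhatt–Lurie. The localization in Lemma 6 is Gabber's. That existing Cohen–Macaulay algebras can be enlarged to aic domains is due to Dietz in characteristic $p$, and to Gabber–Ramero in the perfectoid case [GR, Theorem 17.5.96, as quoted in NS, Theorem 5.8]. Here such an enlargement is the source of both existence and functoriality. Lemma 9 is a variant of Cohen factorization [AFH]. The passage to characteristic zero is the standard one; compare [AS].

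### Classical results used

Besides basic commutative algebra, we use the following.

**(F1)** Let $x_1,\dots,x_d$ be regular on a ring $B$, and put $I=(x_1,\dots,x_d)$. Then $x_1^e,\dots,x_d^e$ is regular for all $e\ge1$, and $\operatorname{gr}_IB$ is the polynomial ring over $B/I$ on the classes of the $x_i$ [Mat, Theorems 16.1, 16.2].

**(F2)** If one system of parameters of a noetherian local ring $(S,\mathfrak n)$ is regular on an $S$-algebra, then the $\mathfrak n$-adic completion of that algebra is Cohen–Macaulay [BH, Corollary 8.5.3].

**(F3)** A complete local domain is finite over a subring $\Lambda[[x_1,\dots,x_m]]$. Here $\Lambda$ is a field in equal characteristic, and otherwise a Cohen ring, that is, a complete discrete valuation ring with uniformizer $p$ [Mat, Theorem 29.4]. A local homomorphism out of a Cohen ring lifts along any surjection of complete local rings [EGA, $0_{\mathrm{IV}}$, 19.8.6].

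**(F4)** In the Witt vectors of any $\mathbb F_p$-algebra, $p\cdot(y_0,y_1,\dots)=(0,y_0^p,y_1^p,\dots)$. If $E$ is perfect, then $W(E)$ is $p$-torsion-free and $p$-adically complete, $W(E)/p=E$, and $(a_0,a_1,\dots)=\sum_i[a_i^{1/p^i}]p^i$, where $[a]=(a,0,0,\dots)$ [Se, II §6].

**(F5)** For a field $k$, a finite system of polynomial equations over $k[X]$ that has a solution in $k[[X]]$ has one in the henselization of $k[X]_{(X)}$ [Ar, Theorem 1.10].

We need (F5), together with the compactness theorem of first-order logic, only in equal characteristic zero. We also recall a standard consequence of (F1).

**Lemma 1.** *Let $x_1,\dots,x_d$ be regular on $B$, and let $\widehat B$ be the completion for $I=(x_1,\dots,x_d)$. Then the sequence is regular on $\widehat B$ in every order, and each $\widehat B/x_i\widehat B$ is $I$-adically complete.*

*Proof.* Since $I$ is finitely generated, $\widehat B$ is complete and has the same associated graded ring as $B$. This is a polynomial ring on the classes of the $x_i$, a condition independent of their order. It gives exact sequences
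$$0\to \widehat B/I^m\widehat B\xrightarrow{x_1}\widehat B/I^{m+1}\widehat B\to \widehat B/(x_1,I^{m+1})\widehat B\to0 .$$
Passing to the limit shows that $x_1$ is a nonzerodivisor and that $\widehat B/x_1\widehat B$ is complete. The associated graded ring of this quotient is the polynomial ring on the remaining classes. Conclude by induction. ∎

## 2. Power series rings

Fix an algebraically closed field $k$. If $k$ has characteristic $p>0$, reserve one variable $t$; in characteristic zero, $t$ is never used. For a finite set $X$ of variables, put
$$
A_X=\begin{cases}k[[X]]&\text{if }t\notin X,\\ W(k)[[X]]/(p-t)&\text{if }t\in X.\end{cases}
$$
This is a complete regular local ring with regular system of parameters $X$. For $Y\subset X$ we have $A_Y=A_X/(X\setminus Y)$.

**Proposition 2.** *Let $X_0\supset\dots\supset X_n$. There are $A_{X_i}$-algebras $C_i$ and homomorphisms $C_{i-1}\to C_i$ compatible with $A_{X_{i-1}}\to A_{X_i}$, such that $C_i$ is an aic domain on which $X_i$ is regular in every order.*

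*If $k$ has characteristic $p$, they can be chosen to form a sequence of $\mathcal O_k$-algebras, where $C_i$ is $(X_i)$-adically complete, perfectoid if $t\in X_i$, and perfect otherwise.*

Until §2.4, $k$ has characteristic $p$.

### 2.1. Perfect algebras and their untilts

Call a $k[X]$-algebra $E$ *good* if it is perfect and $(X)$-adically complete and $X$ is regular on it. By Lemma 1, the order of $X$ does not matter. Maps between such rings are $k[X]$-algebra maps and need not be injective.

**Lemma 3.** *If $X$ is regular in some order on a $k[X]$-algebra $D$, then $D$ maps to a good algebra. In particular, a filtered colimit of good algebras maps to a good algebra.*

*Proof.* Regularity passes to filtered colimits of rings. Let $D'$ be the colimit of $D\to D\to\cdots$ along Frobenius. The image of $X$ in the $j$-th term is $(x^{p^j})_{x\in X}$, which is regular by (F1). So $X$ is regular on the perfect ring $D'$, and by Lemma 1 on its completion
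$$\varprojlim_j D'/(x^{p^j}:x\in X).$$
This completion is perfect, because Frobenius maps each term of the inverse system isomorphically onto the next. ∎

For a good algebra $E$, define
$$E^\sharp=W(E)/(p-[t]),$$
where $t$ is read as $0$ if $t\notin X$. In that case $E^\sharp=E$. Write $z^\sharp$ for the class of $[z]$. The map $z\mapsto z^\sharp$ is multiplicative. We have $E^\sharp/p=E/t$, with $z^\sharp$ corresponding to $z$.

**Lemma 4.** *The ring $E^\sharp$ is an $A_X$-algebra via $x\mapsto x^\sharp$, and an $\mathcal O_k$-algebra via $p^{1/p^j}\mapsto(t^{1/p^j})^\sharp$. It is $(X)$-adically complete, and $X$ is regular on it in every order. If $t\in X$, it is perfectoid.*

*Proof.* We may assume $t\in X$. Let $I=(X)E$, and let $J=(p,[x]:x\in X)$ be its preimage in $W(E)$.

We first check that $W(E)$ is $J$-adically complete. Let $K_m$ be the ideal of Witt vectors whose first $m$ coordinates lie in $I^m$. Since $E$ is complete, $W(E)=\varprojlim W(E)/K_m$. The ideal $K_m$ contains $p^m$ and each $[x]^m$, hence a power of $J$. Conversely, fix a power $q$ of $p$. For large $m$, every $a\in I^m$ satisfies $a^{1/(qp^i)}\in I$ for all $i<q$, and so
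$$[a^{1/p^i}]=[a^{1/(qp^i)}]^q\in J^q .$$
By the expansion in (F4), $K_m\subset J^q$ for large $m$. Thus the two topologies agree.

The sequence consisting of $p$, then $p-[t]$, then the $[x]$ with $x\ne t$, generates $J$. It is regular on $W(E)$ by (F4). By Lemma 1, $E^\sharp$ is $J$-adically complete, and $p=t^\sharp$ together with the other $x^\sharp$ is regular on it in every order. This gives the $A_X$-structure and shows that $E^\sharp$ is $p$-torsion-free.

As a $p$-adically separated quotient of $W(E)$, the ring $E^\sharp$ is $p$-adically complete. This gives the $\mathcal O_k$-structure. Finally, the Frobenius map $E^\sharp/p^{1/p}\to E^\sharp/p$ is the Frobenius map $E/t^{1/p}\to E/t$, which is bijective because $E$ is perfect. ∎

### 2.2. The two operations

**Lemma 5 (adjoining a root).** *Let $E$ be good and let $F\in W(E)[Z]$ be monic and nonconstant. There are a map $E\to E'$ to a good algebra and an element $z\in E'$ such that $F(z^\sharp)=0$ in $E'^\sharp$.*

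*Proof.* Let $\bar F\in E[Z]$ be the reduction of $F$. If $t\notin X$, apply Lemma 3 to $E[z]/(\bar F(z))$, which is a nonzero free $E$-module.

Suppose $t\in X$. We adjoin a universal solution of the Witt vector equation
$$F([z])+[t]\,y=p\,y. \tag{1}$$
Let $P=E[z,y_0,y_1,\dots]$ be a polynomial ring and put $y=(y_0,y_1,\dots)\in W(P)$. Let $H_0,H_1,\ldots\in P$ be the Witt coordinates of the left side of (1). By (F4), equation (1) holds in $W(D)$, where
$$D=P/(G_0,G_1,\dots),\qquad G_0=H_0,\qquad G_i=y_{i-1}^p-H_i\quad(i\ge1).$$

Reduce modulo $t$. The term $[t]y$ vanishes in $W(P/t)$, so the $H_i$ become the coordinates of $F([z])$. These lie in $(E/t)[z]$ and involve none of the $y_j$. Thus, modulo $t$, the equations are
$$\bar F(z)=0,\qquad y_0^p=h_1(z),\qquad y_1^p=h_2(z),\qquad\dots$$
with $h_i\in(E/t)[z]$. Each is monic in a new variable. Hence $D/t$ is a nonzero free $E/t$-module, and $G_i$ is a nonzerodivisor on $P/(t,G_0,\dots,G_{i-1})$.

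If $t$ is a nonzerodivisor on a ring $B$, and $G$ is a nonzerodivisor on $B/t$, then $t$ is a nonzerodivisor on $B/G$. Indeed, $ta=Gb$ forces $b=tc$ and then $a=Gc$. By induction, $t$ is a nonzerodivisor on every $P/(G_0,\dots,G_i)$, and so on their colimit $D$.

Therefore $X$, with $t$ placed first, is regular on $D$. Map $D$ to a good algebra $E'$ by Lemma 3. Equation (1) says that $F([z])=(p-[t])y$ in $W(E')$, so $F(z^\sharp)=0$. ∎

**Lemma 6 (killing a factor).** *Let $E$ be good and let $ab=0$ in $E$. There is a map from $E$ to a good algebra that kills $a$ or $b$.*

*Proof.* We may assume $a\neq0$. Put
$$\alpha=(a^{1/p^j})_{j\ge0}\in E^{\mathbb N},\qquad D=E^{\mathbb N}[1/\alpha],$$
and map $E$ to $D$ diagonally. Since $E$ is reduced, $\alpha b=0$. So $b$ maps to zero in $D$.

The nonzerodivisor conditions on $X$ pass to products and to localizations. Suppose that $(X)D=D$. Then $\alpha^{p^m}\in(X)E^{\mathbb N}$ for some $m$. The coordinate of index $m+j$ gives $a^{1/p^j}\in(X)E$, so $a\in(X)^{p^j}E$ for every $j$. As $E$ is separated, $a=0$, a contradiction.

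Hence $X$ is regular on $D$, and Lemma 3 applies. ∎

### 2.3. Iteration

**Lemma 7.** *Every good algebra $E$ maps to a good algebra $E'$ such that $E'^\sharp$ is an aic domain.*

*Proof.* Well-order the nonconstant monic polynomials over $W(E)$ and the pairs $a,b\in E$ with $ab=0$. Treat them in turn by Lemmas 5 and 6, using Lemma 3 at limit stages. This gives a map $E\to T(E)$ of good algebras such that each of these polynomials has a root of the form $z^\sharp$ in $T(E)^\sharp$, and one member of each pair is zero in $T(E)$.

Let $\omega_1$ be the first uncountable ordinal. Define good algebras $E_\lambda$ for $\lambda<\omega_1$ by $E_0=E$ and $E_{\lambda+1}=T(E_\lambda)$, again using Lemma 3 at limit stages. Put
$$E'=\varinjlim_{\lambda<\omega_1}E_\lambda .$$
Any countable collection of elements of $E'$ and equations between them comes from a single $E_\lambda$.

The ring $E'$ is perfect and $X$ is regular on it. It is also complete. An element of $\bigcap_m(X)^mE'$ comes from $\bigcap_m(X)^mE_\lambda=0$ for some $\lambda$. Likewise, a series $\sum e_m$ with $e_m\in(X)^mE'$ comes from such a series in some $E_\lambda$, where it converges. So $E'$ is good, and by construction it is a domain.

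A nonconstant monic polynomial over $E'^\sharp$ lifts to a monic polynomial over $W(E')$. Its coefficients have countably many Witt coordinates, so it comes from some $W(E_\lambda)$. It therefore has a root of the form $z^\sharp$ in $E'^\sharp$. Taking linear polynomials shows that the multiplicative map $z\mapsto z^\sharp$ is surjective.

To see that $E'^\sharp$ is a domain, it now suffices to show that $z^\sharp=0$ implies $z=0$. This is clear if $t\notin X$. If $t\in X$, reduction modulo $p$ gives $z=tz_1$. Then $pz_1^\sharp=0$, so $z_1^\sharp=0$ by Lemma 4. Repeating gives $z\in\bigcap_mt^mE'=0$. ∎

### 2.4. Proof of Proposition 2

**Characteristic $p$.** By Lemmas 3 and 7, there is a good $k[X_0]$-algebra $E_0$ such that $E_0^\sharp$ is an aic domain. Suppose $E_{i-1}$ has been constructed. Since $X_{i-1}$ is regular on it in every order, $X_i$ is regular on the $k[X_i]$-algebra
$$E_{i-1}/(X_{i-1}\setminus X_i).$$
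By the same two lemmas, this quotient maps to a good $k[X_i]$-algebra $E_i$ such that $E_i^\sharp$ is an aic domain.

Put $C_i=E_i^\sharp$. Functoriality of $W$ gives maps $C_{i-1}\to C_i$, including at a step where $t$ is sent to $0$. By continuity they are linear over $A_{X_{i-1}}$ and over $\mathcal O_k$. Lemma 4 gives the remaining properties.

**Characteristic $0$.** Write $X=X_0$. The required data are rings and homomorphisms $C_0\to\dots\to C_n$, together with an element $c_a\in C_0$ for each $a\in k[[X]]$, such that:

1. each $C_i$ is an aic domain;
2. the $c_x$ with $x\in X_i$ are regular on $C_i$ in every order, and those with $x\in X\setminus X_i$ vanish in $C_i$;
3. $c_1=1$, $c_{a+b}=c_a+c_b$ and $c_{ab}=c_ac_b$ for all $a,b$.

These are first-order axioms. By compactness, it suffices to satisfy 1, 2 and finitely many instances of 3. Those instances involve only elements of some finitely generated $\mathbb Z[X]$-subalgebra $T\subset k[[X]]$. It is therefore enough to find a $\mathbb Z[X]$-algebra map $T\to\kappa[[X]]$ with $\kappa=\overline{\mathbb F}_p$ for some $p$. The case already proved, over $\kappa$ and without $t$, then supplies the $C_i$.

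By (F5), $T$ maps over $\mathbb Z[X]$ to an étale $k[X]$-algebra that has a $k$-point above the origin. The étale algebra, the map and the point are all defined over a finitely generated subring of $k$. That subring maps to $\kappa=\overline{\mathbb F}_p$ for some $p$. After base change, $T$ maps to an étale $\kappa[X]$-algebra with a $\kappa$-point above the origin. The completion at this point is $\kappa[[X]]$. ∎

## 3. Reduction to power series rings

The next lemma is classical; compare [Bo, V §2].

**Lemma 8.** *Let $B$ be a domain, $C$ an aic domain, and $\varphi\colon B\to C$ a homomorphism.*

*(a) The map $\varphi$ extends to a homomorphism $\varphi^+\colon B^+\to C$.*

*(b) Suppose $B$ is normal. Let $\pi\colon C\to C'$ be a homomorphism to a domain, and let $\psi\colon B^+\to C'$ extend $\pi\varphi$. Then $\varphi^+$ can be chosen so that $\pi\varphi^+=\psi$.*

*Proof.* (a) Choose a prime $\mathfrak q$ of $B^+$ lying over $\ker\varphi$. Embed $B^+/\mathfrak q$, compatibly with $\varphi$, in an algebraic closure of the fraction field of $C$. The image is integral over $C$, so it lies in $C$.

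(b) Take any $\varphi^+$ and put $\chi=\pi\varphi^+$. It suffices to find $\sigma$ in the profinite group $G=\operatorname{Aut}(B^+/B)$ with $\psi=\chi\sigma$, for then we can replace $\varphi^+$ by $\varphi^+\sigma$. By compactness of $G$, it suffices to achieve this equality on finitely many elements $b_1,\dots,b_r$.

Let $\ell=\sum b_jU_j$, with indeterminates $U_j$. Let $Q(Z)=\prod(Z-\ell')$, where $\ell'$ runs over the finite $G$-orbit of $\ell$. The coefficients of $Q\in B^+[U,Z]$ are $G$-invariant, hence purely inseparable over the fraction field of $B$. Since $B$ is normal, some power $Q^e$ lies in $B[U,Z]$. Thus $\chi(Q)^e=\psi(Q)^e$, and this polynomial vanishes at $Z=\psi(\ell)$. As $C'[U]$ is a domain, $\psi(\ell)=\chi(\sigma\ell)$ for some $\sigma\in G$. ∎

Let $R$ be a complete local domain. Call a homomorphism $R^+\to A_X^+$ *admissible* if it restricts to a local homomorphism $R\to S$ for some finite $A_X$-subalgebra $S\subset A_X^+$. Every such $S$ is a complete local domain. Call the homomorphism *parameter-preserving* if, in addition, it sends every system of parameters of $R$ to part of a system of parameters of $S$.

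**Lemma 9.** *Every admissible map $\psi\colon R^+\to A_Y^+$ factors as*
$$R^+\xrightarrow{\ \iota\ }A_X^+\xrightarrow{\ \pi\ }A_Y^+,$$
*where $X\supset Y$, the map $\iota$ is parameter-preserving, and $\pi$ extends $A_X\to A_Y$. Moreover, $t\in X$ if and only if $R$ has mixed characteristic.*

*Proof.* Choose $S\subset A_Y^+$ as in the definition of admissibility, and choose $B=\Lambda[[x_1,\dots,x_m]]\subset R$ as in (F3). Then $B$ is normal and $B^+=R^+$. Put $Y'=Y\cup\{t\}$ if $R$ has mixed characteristic, and $Y'=Y$ otherwise. In the second case $t\notin Y$, because $S$ contains a field.

We first find a finite extension domain $S'$ of $A_{Y'}$, a surjection $S'\to S$ extending $A_{Y'}\to A_Y$, and a local lift $\Lambda\to S'$ of $\psi|_\Lambda$. If $Y'=Y$, take $S'=S$. Otherwise, extend $A_{Y'}\to A_Y$ to $A_{Y'}^+\to A_Y^+$ by Lemma 8(a). This map is surjective, because every monic polynomial over $A_Y$ lifts to $A_{Y'}$ and splits over $A_{Y'}^+$. Let $S'$ be generated over $A_{Y'}$ by lifts of finitely many generators of $S$, and lift $\psi|_\Lambda$ by (F3).

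Choose lifts $a_j\in S'$ of the $\psi(x_j)$. They lie in the maximal ideal. Take new variables $u_1,\dots,u_m$ and put
$$X=Y'\cup\{u_1,\dots,u_m\},\qquad S''=S'[[u_1,\dots,u_m]].$$
Then $S''$ is a finite extension domain of $A_X$, so we may identify $S''^+$ with $A_X^+$. Using the lift on $\Lambda$, factor $\psi|_B$ into local homomorphisms
$$B\xrightarrow{\ x_j\mapsto a_j+u_j\ }S''\xrightarrow{\ u_j\mapsto0\ }S .$$
By Lemma 8(a), the second map extends to $\pi\colon A_X^+\to A_Y^+$. By Lemma 8(b), the first extends to $\iota\colon R^+\to A_X^+$ with $\pi\iota=\psi$.

The ring $\widetilde S=S''[\iota(R)]$ is finite over $A_X$, and $R\to\widetilde S$ is local. The $a_j$ are nilpotent modulo $(Y')$, so $Y'$ together with the $a_j+u_j$ is a system of parameters of $\widetilde S$. It contains the image of a system of parameters of $R$, namely $x_1,\dots,x_m$, together with $p$ in mixed characteristic. Any other system of parameters of $R$ has the same length and the same radical, so it can be substituted for this one. Hence $\iota$ is parameter-preserving. ∎

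## 4. Proof of the Theorem

Let $k$ be an algebraic closure of the residue field of $R_n$. By Lemma 8(a), the map $R_n\to k$ extends to an admissible map $R_n^+\to k=A_\emptyset^+$. Lemma 9 gives a parameter-preserving map $\iota_n\colon R_n^+\to A_{X_n}^+$.

Once $\iota_i$ is constructed, the composite $\iota_if_i^+$ is admissible, and we apply Lemma 9 to it. Descending in this way gives sets $X_0\supset\dots\supset X_n$ and the upper half of a commutative diagram

$$
\begin{array}{ccccccc}
R_0^+&\xrightarrow{f_1^+}&R_1^+&\longrightarrow&\cdots&\xrightarrow{f_n^+}&R_n^+\\
\downarrow{\scriptstyle\iota_0}&&\downarrow{\scriptstyle\iota_1}&&&&\downarrow{\scriptstyle\iota_n}\\
A_{X_0}^+&\longrightarrow&A_{X_1}^+&\longrightarrow&\cdots&\longrightarrow&A_{X_n}^+\\
\downarrow&&\downarrow&&&&\downarrow\\
C_0&\longrightarrow&C_1&\longrightarrow&\cdots&\longrightarrow&C_n .
\end{array}
$$

Each $\iota_i$ is parameter-preserving, and $t\in X_i$ exactly when $R_i$ has mixed characteristic.

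Take the bottom row from Proposition 2. Extend $A_{X_n}\to C_n$ to $A_{X_n}^+$ by Lemma 8(a). The rings $A_{X_i}$ are normal and the $C_i$ are aic domains. So Lemma 8(b) gives the other lower vertical maps, from right to left, with all squares commuting.

Replace each $C_i$ by its $(X_i)$-adic completion. The bottom maps extend, since they send $(X_{i-1})$ into $(X_i)$. In residue characteristic $p$ this changes nothing, so the additional properties claimed in the Theorem hold by Proposition 2.

The set $X_i$ is a system of parameters of every finite $A_{X_i}$-subalgebra $S\subset A_{X_i}^+$. By (F2), $C_i$ is Cohen–Macaulay over every such $S$. Since $\iota_i$ is parameter-preserving, every system of parameters of $R_i$ maps to the beginning of a system of parameters of such an $S$, and is therefore regular on $C_i$. Thus $C_i$ is a Cohen–Macaulay $R_i$-algebra. ∎

## References

- [A1] Y. André, *Le lemme d'Abhyankar perfectoïde*, Publ. Math. IHÉS 127 (2018), 1–70.
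- [A2] Y. André, *La conjecture du facteur direct*, Publ. Math. IHÉS 127 (2018), 71–93.
- [A3] Y. André, *Weak functoriality of Cohen–Macaulay algebras*, J. Amer. Math. Soc. 33 (2020), 363–380; arXiv:1801.10010.
- [Ar] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969).
- [AS] M. Aschenbrenner, H. Schoutens, *Lefschetz extensions, tight closure and big Cohen–Macaulay algebras*, Israel J. Math. 161 (2007).
- [AFH] L. Avramov, H.-B. Foxby, B. Herzog, *Structure of local homomorphisms*, J. Algebra 164 (1994).
- [Bh] B. Bhatt, *Cohen–Macaulayness of absolute integral closures*, arXiv:2008.08070.
- [BS] B. Bhatt, P. Scholze, *Prisms and prismatic cohomology*, Ann. of Math. 196 (2022), 1135–1275.
- [Bo] N. Bourbaki, *Commutative Algebra*, Chapters 1–7.
- [BH] W. Bruns, J. Herzog, *Cohen–Macaulay Rings*, Cambridge University Press, 1993.
- [Di] G. Dietz, *Big Cohen–Macaulay algebras and seeds*, Trans. Amer. Math. Soc. 359 (2007).
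- [EGA] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique IV, première partie*, Publ. Math. IHÉS 20 (1964).
- [Ga] O. Gabber, *Remarks on big Cohen–Macaulay algebras and on ramification over log-regular rings*, MSRI lecture and subsequent notes, 2018.
- [GR] O. Gabber, L. Ramero, *Almost Rings and Perfectoid Rings*, book manuscript.
- [HM] R. Heitmann, L. Ma, *Big Cohen–Macaulay algebras and the vanishing conjecture for maps of Tor in mixed characteristic*, Algebra Number Theory 12 (2018).
- [HH1] M. Hochster, C. Huneke, *Infinite integral extensions and big Cohen–Macaulay algebras*, Ann. of Math. 135 (1992).
- [HH2] M. Hochster, C. Huneke, *Applications of the existence of big Cohen–Macaulay algebras*, Adv. Math. 113 (1995).
- [Ma] L. Ma, *A short proof of the direct summand theorem via the flatness lemma*, note, math.purdue.edu/~ma326/DSC.pdf.
- [MSTWW] L. Ma, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *An analog of adjoint ideals and PLT singularities in mixed characteristic*, arXiv:1910.14665.
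- [Mat] H. Matsumura, *Commutative Ring Theory*, Cambridge University Press, 1986.
- [NS] K. Nakazato, K. Shimomoto, *A variant of perfectoid Abhyankar's lemma and almost Cohen–Macaulay algebras*, arXiv:2002.03512.
- [Se] J.-P. Serre, *Local Fields*, Springer, 1979.
- [Sh] K. Shimomoto, *Integral perfectoid big Cohen–Macaulay algebras via André's theorem*, arXiv:1706.06946.
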